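\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\RE}{Re}

\begin{document}

\title[The sharp threshold for ideal MHD]{The sharp Sobolev threshold for the ideal incompressible magnetohydrodynamics equations with a background field}
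\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the ideal incompressible magnetohydrodynamic (MHD) system on $\R^n$, $n\ge2$, with a nonzero magnetic field at infinity. For $0<s\le\frac n2+1$, we prove that the Cauchy problem is locally well-posed in $H^s$ near a given datum if and only if $s>\frac{n+1}2$ and the initial magnetic field has no zero. Well-posedness holds for large data, in both Eulerian and Lagrangian coordinates, with unconditional uniqueness. The earlier results of Zhang and of Giardi in this range require a constant initial field. Our main tool is a bilinear estimate for transport along two transversal H\"older continuous vector fields. In all the remaining cases, endpoints included, we prove norm inflation at every datum and nonexistence of $H^s$ solutions for generic data. For $s\le\frac{n+1}2$ this happens even when the initial field is constant.
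\end{abstract}

\maketitle

\section{Introduction}

The ideal incompressible MHD system describes an inviscid, perfectly conducting fluid together with the magnetic field that it carries. In Eulerian coordinates on $\R^n$, $n\ge2$, it reads
\begin{equation}\label{MHD}
\begin{cases}
\partial_tv+v\cdot\nabla v-b\cdot\nabla b+\nabla q=0,\\
\partial_tb+v\cdot\nabla b-b\cdot\nabla v=0,\\
\Div v=\Div b=0,\qquad (v,b)|_{t=0}=(v_0,b_0).
\end{cases}
\end{equation}
Here $v$ is the velocity, $b$ is the magnetic field and $q$ is the total pressure. We fix a vector $b_\infty\neq0$ and ask for which data with $v_0,\,b_0-b_\infty\in H^s(\R^n)$ the problem is locally well-posed.

We use the Els\"asser variables
\[
Z^\pm=v\pm b,\qquad z^\pm=Z^\pm\mp b_\infty,\qquad z=(z^+,z^-),
\]
and identify $(v,b)$ with $z$. If $\PP$ denotes the Leray projector, then \eqref{MHD} becomes
\begin{equation}\label{Els}
\partial_tz^\pm+\PP\Div(z^\pm\otimes Z^\mp)=0,\qquad z|_{t=0}=z_0 .
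\end{equation}
Let $\cH^s$ be the space of pairs $z$ of divergence-free $H^s$ vector fields. Data and solutions are called \emph{smooth} if they lie in $\cH^\infty=\bigcap_s\cH^s$ and in $C([0,T];\cH^\infty)$, respectively. For $s>0$, an \emph{$H^s$ solution} is a weakly continuous $z\in L^\infty([0,T];\cH^s)$ which solves \eqref{Els} in the sense of distributions and satisfies $\|z(t)\|_{L^2}\le\|z_0\|_{L^2}$. The last condition is automatic when $s>\frac n2$.

The Lagrangian flow $X$ is defined by
\[
\partial_tX(t,y)=v(t,X(t,y)),\qquad X(0,y)=y.
\]
Throughout the paper $E$ is the identity matrix and
\[
s_*=\frac{n+1}2 .
\]

\subsection{Previous results}
For $b\equiv0$, \eqref{MHD} is the incompressible Euler system. Bourgain and Li \cite{BL} proved that it is strongly ill-posed in $H^{n/2+1}$ for $n=2,3$, and Jeong and Kim \cite{JK} treated all $n\geq3$. Luo \cite{Luo} proved norm inflation for $n=3$ and $0<s<\frac52$. Wan, Ye and Yin \cite{WYY} obtained inflation of the magnetic field for \eqref{MHD} in the same range, for small compactly supported data without a background field.

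Local well-posedness of \eqref{MHD} for $s>\frac n2+1$ is classical; see Schmidt \cite{Sch}, Secchi \cite{Sec} and Chen, Miao and Zhang \cite{CMZ}. Small, regular and localized perturbations of a nonzero constant field give global solutions. This goes back to Bardos, Sulem and Sulem \cite{BSS}; see also \cite{CL,HXY,WZ}.

Zhang \cite{Zhang} discovered that a background field lowers the regularity needed in the local theory. If $b_0\equiv b_\infty$, then $\nabla X$ solves a one-dimensional wave equation with constant coefficients whose source contains a null form. For $2\le n\le4$ and $s_*<s\le\frac n2+1$, Zhang solved this Lagrangian system in the class
\begin{equation}\label{Zclass}
\nabla X-E\in C^1([0,T];H^{s-1}),\qquad (b_\infty\cdot\nabla)\nabla X\in C([0,T];H^{s-1}),
\end{equation}
with Lipschitz dependence on $v_0\in H^s$. Giardi \cite{Gia} then proved existence and uniqueness in $C([0,T];H^s)$ for the Eulerian problem, in the same range of $s$ and in all dimensions, and showed that the flow is bi-Lipschitz. His theorem also assumes $b_0\equiv b_\infty$. For general $v_0\in H^s$, its existence time depends on a frequency modulus of $v_0$ as well as on the norm.

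\subsection{Motivation}
Two questions raised in \cite{Zhang} are not answered by these works. The first is whether $b_0$ may be nonconstant, for instance a small perturbation of $b_\infty$. The second is to find the sharp regularity for the Cauchy problem.

For nonconstant $b_0$ the Lagrangian wave operator is $\partial_t^2-(b_0\cdot\nabla)^2$. Its coefficients are not Lipschitz, so the space-time Fourier analysis of \cite{Zhang,Gia} does not apply. We work in Eulerian coordinates instead. The waves $z^+$ and $z^-$ travel with velocities $Z^-$ and $Z^+$, and every nonlinear term contains one wave of each kind. Since $Z^+-Z^-=2b$, two characteristics of different families stay within distance $r$ of each other only for a time $O(r)$, provided that $b\ne0$. This fact needs no Lipschitz bound, and it gains half a derivative over Bernstein's inequality.

The same picture suggests two mechanisms for ill-posedness. A wave concentrated in a thin tube along a field line shears the opposite wave during the whole crossing. For such a wave, $H^{s_*}(\R^n)$ scales like $H^{(n-1)/2+1}(\R^{n-1})$, which does not control the size of the shear. At a zero of $b$ the two families do not separate at all, and there should be no gain.

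\subsection{Statement of the results}

\begin{theorem}\label{thmA}
Let $n\ge2$, $s>\frac{n+1}2$ and $M,\delta>0$, and set
\[
\cU=\{z_0\in\cH^s:\ \|z_0\|_{H^s}<M,\ \inf|b_0|>\delta\}.
\]
There is $T>0$, depending only on $n,s,M,\delta$ and $|b_\infty|$, with the following properties.
\begin{enumerate}
\item For every $z_0\in\cU$, \eqref{MHD} has a solution $z\in C([0,T];\cH^s)$ with $|b|\ge\delta/2$. It is the only $H^s$ solution with this datum, and it is smooth if $z_0$ is smooth.
\item The trajectories of $v$ are unique. The flow preserves volume and satisfies $|\nabla X-E|\le\frac12$ and
\[
X-\id\in C^1([0,T];H^s),\qquad b_0\cdot\nabla X-b_\infty\in C([0,T];H^s).
\]
\item The functions $z$, $X-\id$ and $b_0\cdot\nabla X-b_\infty$ depend continuously on $z_0\in\cU$ in these spaces.
\end{enumerate}
\end{theorem}

Neither hypothesis of Theorem \ref{thmA} can be relaxed.

\begin{theorem}\label{thmB}
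Let $n\ge2$, and let $s$ and the closed set $\cD\subset\cH^s$ be as in one of the following cases:
\begin{enumerate}
\item[(a)] $0<s\le\frac{n+1}2$, and either $\cD=\cH^s$ or $\cD=\{z_0\in\cH^s: b_0\equiv b_\infty\}$;
\item[(b)] $\frac{n+1}2<s\le\frac n2+1$, and $\cD=\{z_0\in\cH^s: b_0\text{ has a zero}\}$.
\end{enumerate}
Then the following statements hold.
\begin{enumerate}
\item For every $z_0\in\cD$ and $\varepsilon>0$ there are $t_0\in(0,\varepsilon]$ and a smooth solution $\tilde z$ on $[0,t_0]$ such that
\[
\tilde z(0)\in\cD,\qquad\|\tilde z(0)-z_0\|_{H^s}\le\varepsilon,\qquad\|\tilde z(t_0)\|_{H^s}\ge\varepsilon^{-1}.
\]
\item For all $z_0$ in a dense $G_\delta$ subset of $\cD$, there is no $H^s$ solution on any interval $[0,T]$ with $T>0$.
\end{enumerate}
\end{theorem}

Theorem \ref{thmB} concerns Eulerian norms. The exponent $s_*$ is also optimal for the Lipschitz estimate of \cite{Zhang} in the Lagrangian class \eqref{Zclass}.

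\begin{proposition}\label{propC}
Let $n\ge2$, $0<s\le\frac{n+1}2$ and $T,\varepsilon>0$. There are two smooth solutions on $[0,T]$, with data $(v_0,b_\infty)$ and $(\bar v_0,b_\infty)$ and flows $X$ and $\bar X$, such that $\|v_0\|_{H^s},\|\bar v_0\|_{H^s}\le\varepsilon$ and
\[
\|(\partial_t+b_\infty\cdot\nabla)(\nabla X-\nabla\bar X)(T)\|_{H^{s-1}}>\varepsilon^{-1}\|v_0-\bar v_0\|_{H^s}.
\]
\end{proposition}

\begin{remark}
\begin{enumerate}
\item For $s>s_*$ the field $b_0$ is continuous and tends to $b_\infty$, so $\inf|b_0|>0$ exactly when $b_0$ has no zero. The two theorems therefore cover every datum and every $0<s\le\frac n2+1$.
\item Theorem \ref{thmA} imposes no smallness and no condition on the geometry of the field lines. When $b_0\equiv b_\infty$, it recovers the regularity \eqref{Zclass} and the Eulerian existence and uniqueness of \cite{Gia}, with an existence time controlled by the norm alone.
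\item Proposition \ref{propC} rules out Lipschitz dependence in the Lagrangian norms. We do not decide whether a weaker form of continuity survives in those norms for $s\le s_*$.
\end{enumerate}
\end{remark}

\begin{remark}
Several ingredients have precedents. The use of the null structure to reach $s>s_*$ is due to Zhang \cite{Zhang}. For constant speeds, Lemma \ref{bil} reduces to the computation in null coordinates on which \cite{Gia} is based. Estimates of transversal interactions in physical space are classical for one-dimensional hyperbolic systems \cite{Glimm,BB}, and the div-curl method of \cite{HTZ} is in the same spirit. We obtain continuity from slowly growing frequency weights, as in \cite{KT}. Theorem \ref{thmB} follows the principle of Bourgain and Li \cite{BL} that a large Lagrangian deformation inflates a high-frequency perturbation. We implement it with short-wave expansions of the kind used in \cite{FV,LH}.
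\end{remark}

\subsection{Notations}
We write $A\lesssim B$ for $A\le CB$, and $\|\cdot\|_p$ for the spatial $L^p$ norm. Matrices carry the operator norm. We put $x=(x_1,x')$ with $x'=(x_2,\dots,x_n)$. The symbol of $\PP$ is $\Pi(\xi)=E-\xi\otimes\xi/|\xi|^2$, and $\QQ=1-\PP$. For a vector field $V$ we set $D_V=\partial_t+V\cdot\nabla$, and we abbreviate $D_\pm=D_{Z^\pm}$.

Let $1=\sum_{k\ge0}P_k$ be a standard Littlewood--Paley decomposition. The symbol of $P_0$ is supported in $|\xi|\le2$, and that of $P_k$, $k\geq1$, in $2^{k-1}\le|\xi|\le2^{k+1}$. In Sections \ref{sec:pre}--\ref{sec:A} we write $f_k=P_kf$ for functions $f$, except that $z_0,v_0,b_0$ always denote initial data.

Finally, we fix an integer $m>\frac n2+1$ and put $\|f\|_{(\lambda)}^2=\sum_{j=0}^m\lambda^{-2j}\|\nabla^jf\|_2^2$ for $\lambda\ge1$. Plancherel's theorem and the rescaled Sobolev inequality give
\begin{equation}\label{semi}
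\|f\|_{H^s}\lesssim\lambda^s\|f\|_{(\lambda)}\quad(0\le s\le m),\qquad
\lambda\|f\|_\infty+\|\nabla f\|_\infty\lesssim\lambda^{1+\frac n2}\|f\|_{(\lambda)}.
\end{equation}

\subsection{Organization of the paper}
Section \ref{sec:form} records the transport structure of \eqref{MHD}. Section \ref{sec:pre} contains a commutator estimate and a stability result, and Section \ref{sec:bil} contains the bilinear estimates. Theorem \ref{thmA} is proved in Section \ref{sec:A}. Theorem \ref{thmB} and Proposition \ref{propC} are proved in Section \ref{sec:B}. The appendix proves the stability result.

\section{The MHD equations along characteristics}\label{sec:form}

If $u$ and $f$ are divergence-free, then $\Div(u\cdot\nabla f)=\partial_ju^k\partial_kf^j$ is symmetric in $u$ and $f$. Hence
\begin{equation}\label{sym}
\QQ(u\cdot\nabla f)=\QQ(f\cdot\nabla u).
\end{equation}
An $H^s$ solution with $s>\frac n2$ has $\partial_tz\in L^\infty H^{s-1}$, because $H^s$ is an algebra. For such a solution, \eqref{Els} reads
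\begin{equation}\label{char}
D_\mp z^\pm=-\nabla q=\QQ(z^-\cdot\nabla z^+).
\end{equation}

We use the classical local theory \cite{Sch,Sec,CKS,CMZ} in the following form. A smooth datum has a unique smooth solution on a maximal interval $[0,T^*)$. It conserves $\|z^\pm\|_2$, and if $T^*<\infty$, then $\int_0^{T^*}\|\nabla z\|_\infty\,dt=\infty$. The background field only adds the terms $\mp b_\infty\cdot\nabla z^\pm$, which drop out of all Sobolev energy estimates.

\begin{lemma}\label{flows}
For a smooth solution and $\theta\in\R$, let $X_\theta$ be the flow of $v+\theta b$. Let $\Psi_t$ be the flow of $b_0$. Then
\[
b(t,X_\theta)=b_0\cdot\nabla X_\theta,\qquad X_{\theta'}(t,y)=X_\theta\big(t,\Psi_{(\theta'-\theta)t}(y)\big).
\]
\end{lemma}

\begin{proof}
The second equation of \eqref{MHD} gives $D_{v+\theta b}\,b=b\cdot\nabla(v+\theta b)$. So both sides of the first identity solve the same linear ODE with the same initial value. By the first identity, the right side of the second is an integral curve of $v+\theta b+(\theta'-\theta)b$ starting at $y$.
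\end{proof}

We write $X_\pm=X_{\pm1}$ for the flows of $Z^\pm$.

\section{Preliminaries}\label{sec:pre}

For $l\ge0$ define
\[
\cM_lf=(\varrho_l*|f|^2)^{1/2},\qquad\varrho_l(x)=2^{ln}(1+2^l|x|)^{-2n}.
\]
Then
\begin{equation}\label{M1}
\|\cM_lf\|_\infty\le2^{ln/2}\|f\|_2,\qquad\cM_lf(x)\le(1+2^l|x-y|)^n\cM_lf(y).
\end{equation}
The functions $f_l$, $2^{-l}\nabla f_l$ and $2^{-l}\nabla P_kf_l$ are convolutions of $f_l$ with kernels bounded by $C\varrho_l$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{M2}
2^l|f_l|+|\nabla f_l|+|\nabla P_kf_l|\lesssim2^l\cM_lf_l .
\end{equation}
We also recall the support rules for products. If $P_k(f_jg_l)\neq0$, then $\max(j,l)\ge k-2$. If in addition $|j-l|\ge3$, then $\max(j,l)\le k+2$.

\begin{lemma}\label{comm}
Let $u,f\in H^s$ with $s>\frac n2$ and $\Div u=0$. Then
\[
\|[P_k,u\cdot\nabla]f\|_2\lesssim\sum_{j\ge k-4}\ \sum_{l\le j+2}2^l\big(\|u_j\,\cM_lf_l\|_2+\|f_j\,\cM_lu_l\|_2\big).
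\]
If $f$ is a divergence-free vector field, then $\|P_k\QQ(u\cdot\nabla f)\|_2$ obeys the same bound.
\end{lemma}

\begin{proof}
Expand $u$ and $f$ into dyadic pieces. Both series converge in $L^\infty\cap H^1$.

First take a pair $(u_j,f_l)$ with $l\le j+2$. The terms $P_k(u_j\cdot\nabla f_l)$, $u_j\cdot\nabla P_kf_l$ and $P_k\QQ(u_j\cdot\nabla f_l)$ vanish unless $j\ge k-4$. By \eqref{M2}, their $L^2$ norms are $O(2^l\|u_j\cM_lf_l\|_2)$.

The remaining pairs are $(u_l,f_j)$ with $l\le j-3$. They contribute only if $|j-k|\le2$, and then $l\le k$. By \eqref{sym} and \eqref{M2},
\[
\|P_k\QQ(u_l\cdot\nabla f_j)\|_2\lesssim\|f_j\cdot\nabla u_l\|_2\lesssim2^l\|f_j\cM_lu_l\|_2 .
\]
Let $K_k$ be the kernel of $P_k$. Since $\Div u_l=0$,
\[
[P_k,u_l\cdot\nabla]f_j(x)=\int\nabla K_k(x-y)\cdot\big(u_l(y)-u_l(x)\big)f_j(y)\,dy .
\]
By \eqref{M1} and \eqref{M2}, $|u_l(y)-u_l(x)|\lesssim2^l|x-y|(1+2^k|x-y|)^n\cM_lu_l(y)$. The functions $|x|(1+2^k|x|)^n|\nabla K_k(x)|$ are bounded in $L^1$. Young's inequality therefore bounds this commutator by $C2^l\|f_j\cM_lu_l\|_2$.
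\end{proof}

For $u=(u^+,u^-)\in C^1([0,T];\cH^\infty)$, define the residual
\[
\cR^\pm[u]=\partial_tu^\pm+\PP\big((u^\mp\mp b_\infty)\cdot\nabla u^\pm\big).
\]
The following consequence of the energy method is proved in the appendix.

\begin{proposition}\label{stab}
Given $T,A>0$, there are $c,C>0$ such that the following holds for all $\lambda\ge1$. Suppose that $u\in C^1([0,T];\cH^\infty)$ satisfies $\|\nabla^ju(t)\|_\infty\le A\lambda^{j-1}$ for $1\le j\le m+1$. Let $z_0$ be smooth, and assume that
\[
\mu:=\|z_0-u(0)\|_{(\lambda)}+\sup_{[0,T]}\|\cR[u]\|_{(\lambda)}\le c\lambda^{-1-\frac n2}.
\]
Then the smooth solution $z$ with datum $z_0$ exists on $[0,T]$, and $\sup_{[0,T]}\|z-u\|_{(\lambda)}\le C\mu$.
\end{proposition}

\section{Bilinear estimates for transversal flows}\label{sec:bil}

Let $I=[t_0,t_1]$ with $|I|\le1$. Space-time norms are taken over $I\times\R^n$. We consider functions $f$ with $f\in L^\infty H^1$ and $\partial_tf\in L^\infty L^2$. For a bounded divergence-free field $V$, set
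\[
[f]_V^2=\|f\|_{L^\infty L^2}^2+\|f\|_{L^\infty L^2}\|D_Vf\|_{L^1L^2}.
\]
The $L^2$ energy identity gives
\begin{equation}\label{en}
[f]_V\le\|f(t_0)\|_2+2\|D_Vf\|_{L^1L^2}.
\end{equation}
Two divergence-free fields $V,W$ are called \emph{$(\delta,K)$-transversal} if
\[
|V-W|\ge\delta\quad\text{on }I\times\R^n,\qquad\|V\|_{C^{1/2}(I\times\R^n)}+\|W\|_{C^{1/2}(I\times\R^n)}\le K.
\]
Here the H\"older norm includes the supremum norm.

\begin{lemma}\label{bil}
If $V$ and $W$ are $(\delta,K)$-transversal, then for all $l\ge0$,
\[
\|g\,\cM_lf\|_{L^2L^2}\le C(n,\delta,K)\,2^{l\frac{n-1}2}\,[f]_V[g]_W .
\]
\end{lemma}

\begin{proof}
The mollifications of $V$ and $W$ in $x$ converge uniformly, so they are eventually $(\delta/2,K)$-transversal. The corresponding brackets converge to $[f]_V$ and $[g]_W$, since $f,g\in L^\infty H^1$. We may thus assume that all spatial derivatives of $V$ and $W$ are bounded, as long as we do not use these bounds. The flows $X_V$ and $X_W$ starting at time $t_0$ then preserve volume.

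\textbf{Step 1: the crossing time.} Let $\gamma_1$ and $\gamma_2$ be integral curves of $V$ and $W$. We claim that
\begin{equation}\label{cross}
\big|\{t\in I:|\gamma_1(t)-\gamma_2(t)|\le r\}\big|\le C(\delta,K)\,r\qquad\text{for all }r>0.
\end{equation}
Choose $\rho\in(0,1)$ with $K((K+2)\rho)^{1/2}\le\delta/2$. The claim is trivial for $r\ge\rho$. For $r<\rho$, divide $I$ into at most $2/\rho$ intervals of length at most $\rho$.

Let $J$ be one of these intervals, and suppose that $|\gamma_1(t')-\gamma_2(t')|\le r$ for some $t'\in J$. Put $p=(t',\gamma_1(t'))$ and $d=(V-W)(p)$. For $t\in J$, both points $(t,\gamma_1(t))$ and $(t,\gamma_2(t))$ lie within distance $(K+2)\rho$ of $p$. Hence $|\dot\gamma_1-\dot\gamma_2-d|\le\delta/2$ on $J$. Since $|d|\ge\delta$, the function $(\gamma_1-\gamma_2)\cdot d/|d|$ has derivative at least $\delta/2$ on $J$. So $J$ contributes at most $4r/\delta$ to the left side of \eqref{cross}, and the claim follows.

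\textbf{Step 2: integration over labels.} Set $f^*(y)=\sup_t|f(t,X_V(t,y))|$ and $g^*(y)=\sup_t|g(t,X_W(t,y))|$. Integrating $D_V|f|^2$ along the flow, we get
\[
\|f^*\|_2^2\le\|f(t_0)\|_2^2+2\iint|f||D_Vf|\,dx\,dt\le2[f]_V^2 ,
\]
and likewise $\|g^*\|_2^2\le2[g]_W^2$. The substitutions $x=X_V(t,y)$ and $\tilde x=X_W(t,\tilde y)$, followed by \eqref{cross}, give
\begin{align*}
&\int_I\iint_{|x-\tilde x|\le r}|f(t,x)|^2|g(t,\tilde x)|^2\,dx\,d\tilde x\,dt\\
&\qquad\le\iint f^*(y)^2g^*(\tilde y)^2\,\big|\{t:|X_V(t,y)-X_W(t,\tilde y)|\le r\}\big|\,dy\,d\tilde y\lesssim r\,[f]_V^2[g]_W^2 .
\end{align*}
Finally, $\varrho_l\lesssim2^{ln}\sum_{j\ge0}2^{-2nj}\mathbf 1_{\{|x|\le2^{j-l}\}}$. Take $r=2^{j-l}$ and sum over $j$.
\end{proof}

We next introduce frequency weights. Fix $s>s_*$, and put $\nu=s-s_*$ and $\sigma=s-\lfloor s\rfloor$. A sequence $\omega=(\omega_k)_{k\ge0}$ is \emph{admissible} if $\omega_0=1$ and $1\le\omega_{k+1}/\omega_k\le2^{(1-\sigma)/2}$. Set
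\[
\|f\|_{r,\omega}=\big\|\,2^{kr}\omega_k\|f_k\|_2\,\big\|_{\ell^2_k}.
\]
For $\omega\equiv1$ this is equivalent to the $H^r$ norm. All constants below are independent of $\omega$. For $r>0$, $p\in\{1,2\}$ and $c_j\ge0$, Young's inequality gives
\begin{equation}\label{young}
\Big\|2^{kr}\omega_k\sum_{j\ge k-4}c_j\Big\|_{\ell^p}\le C_r\|2^{kr}\omega_kc_k\|_{\ell^p}.
\end{equation}
The following stationary form of Lemma \ref{bil} will control the Lagrangian flow.

\begin{lemma}\label{mult}
Let $b_0\in b_\infty+H^\infty$ be divergence-free, with $|b_0|\ge\delta$ and $\|b_0-b_\infty\|_{s,\omega}\le R$. There are $\tau_0,C>0$, depending only on $n,s,\delta,R,|b_\infty|$, with the following property. Let $0<\tau\le\tau_0$ and $Y,f\in H^\infty$, and put
\[
\cN=\tau^{-1/2}\|Y\|_{s,\omega}+\tau^{1/2}\|b_0\cdot\nabla Y\|_{s,\omega}.
\]
Then $\|\nabla Y\|_\infty\le C\cN$, and $\|f\nabla Y\|_{r,\omega}\le C\cN\|f\|_{r,\omega}$ for $0\le r\le s-1$.
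\end{lemma}

\begin{proof}
Set $y_k=\|Y_k\|_2+\tau\|b_0\cdot\nabla Y_k\|_2$. Apply Lemma \ref{bil} on $[0,\tau]$ to time-independent functions and to the transversal fields $0$ and $b_0$. For every $g\in H^1$ we obtain
\begin{equation}\label{stat}
\|g\,\cM_lY_j\|_2+\|Y_j\,\cM_lg\|_2\lesssim\tau^{-1/2}2^{l\frac{n-1}2}\|g\|_2\,y_j .
\end{equation}
The quantity $\mathcal Y=\|2^{ks}\omega_ky_k\|_{\ell^2}$ is finite. Lemma \ref{comm} with $u=b_0-b_\infty$, together with \eqref{stat} and \eqref{young}, gives $\mathcal Y\le\tau^{1/2}\cN+C\tau^{1/2}R\,\mathcal Y$. For small $\tau_0$ it follows that
\[
y_k\le2\tau^{1/2}\cN\,2^{-ks}\omega_k^{-1}c_k,\qquad\|c\|_{\ell^2}\le1 .
\]
By \eqref{M2} and \eqref{stat}, $\|g\nabla Y_l\|_2\lesssim\cN2^{-\nu l}\|g\|_2$ for all $g\in H^1$. Hence $\|\nabla Y_l\|_\infty\lesssim\cN2^{-\nu l}$, and the first assertion follows.

For the second assertion, split $f\nabla Y$ into two sums. The last bound and the support rules give
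\[
\Big\|P_k\sum_{l\le j+2}f_j\nabla Y_l\Big\|_2\lesssim\cN\sum_{j\ge k-4}2^{-\nu(j-k)}\|f_j\|_2 .
\]
By Young's inequality, this sum satisfies the required estimate for every $r\ge0$. The other terms are $f_l\nabla Y_j$ with $l\le j-3$, and they contribute to $P_k$ only if $|j-k|\le2$. Write $f_l\nabla Y_j=\nabla(f_lY_j)-Y_j\nabla f_l$. Bernstein's inequality and \eqref{M2} give $\|f_l\nabla Y_j\|_2\lesssim2^j\|Y_j\cM_lf_l\|_2$. Since $\frac{n-1}2=s-1-\nu$ and $r\le s-1$, \eqref{stat} yields
\[
\sum_{l\le j-3}\|f_l\nabla Y_j\|_2\lesssim\cN2^{j(1-s)}\omega_j^{-1}c_j\sum_{l\le j}2^{l(s-1-r-\nu)}\|f\|_{r,\omega}\lesssim\cN2^{-jr}\omega_j^{-1}c_j\|f\|_{r,\omega}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thmA}}\label{sec:A}

In this section constants may depend on $n,s,M,\delta,|b_\infty|$. The time $T\le1$ will be decreased finitely many times, depending only on these quantities.

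\textbf{Step 1: the basic inequality.} Let $z$ be an $H^s$ solution on an interval $I$, with $|I|\le1$ and $\|z\|_{L^\infty H^s}\le R$. By \eqref{Els} and Bernstein's inequality,
\[
\|z_k\|_{L^\infty L^\infty}\lesssim2^{-k/2}R,\qquad\|\nabla_{t,x}z_k\|_{L^\infty L^\infty}\lesssim2^{k/2}(R+R^2).
\]
Summing over $k$, we obtain
\begin{equation}\label{holder}
\|Z^+\|_{C^{1/2}(I\times\R^n)}+\|Z^-\|_{C^{1/2}(I\times\R^n)}\le K(R).
\end{equation}
Assume that $|b|\ge\delta/4$ on $I\times\R^n$. Then $Z^+$ and $Z^-$ are $(\delta/2,K(R))$-transversal. Put
\[
a_k=\sum_\pm[z_k^\pm]_{Z^\mp},\qquad F_k=\sum_\pm\|D_\mp z_k^\pm\|_{L^1L^2},\qquad\cB=\sum_{k\ge0}2^{ks_*}a_k\in[0,\infty].
\]
By \eqref{char}, $D_\mp z_k^\pm=-[P_k,z^\mp\cdot\nabla]z^\pm+P_k\QQ(z^-\cdot\nabla z^+)$. When Lemma \ref{comm} is applied to the right side, each product pairs a piece of $z^+$ with a piece of $z^-$. Lemma \ref{bil} therefore gives
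\begin{equation}\label{basic}
F_k\le C(R)|I|^{1/2}\sum_{j\ge k-4}a_j\sum_{l\le j+2}2^{ls_*}a_l .
\end{equation}

\textbf{Step 2: bounds for smooth solutions.} Let $z_0\in\cU$ be smooth. For $t<T^*$, let $A(t)=\|2^{ks}a_k\|_{\ell^2}$, computed on $I=[0,t]$. This function is continuous, and $A(0)\le C_0M$ with $C_0=C_0(n,s)$. It controls both $\cB$ and $\|z\|_{L^\infty H^s}$.

Suppose that $t\le T$ and $A(t)\le4C_0M$. If $T$ is small, \eqref{holder} implies $|b|\ge\delta/2$ on $[0,t]$. Then \eqref{en} and \eqref{basic} give
\[
a_k\le\sum_\pm\|P_kz_0^\pm\|_2+CT^{1/2}\sum_{j\ge k-4}a_j .
\]
Apply \eqref{young} with $r=s$ and with $r=m$. For small $T$ the last term can be absorbed. We obtain $A(t)\le2C_0M$ and, for every admissible $\omega$,
\begin{equation}\label{apriori}
\sup_{[0,t]}\|z\|_{s,\omega}\lesssim\|z_0\|_{s,\omega},\qquad\sup_{[0,t]}\|z\|_{H^m}\lesssim\|z_0\|_{H^m}.
\end{equation}
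By continuity these bounds hold for all $t\le T$ with $t<T^*$. The $H^m$ bound then shows that $T^*>T$. On $[0,T]$ we have \eqref{apriori}, $|b|\ge\delta/2$ and $\cB\lesssim1$.

\textbf{Step 3: differences.} Let $z$ and $\tilde z$ be as in Step 1 on $I=[t_0,t_1]$, and assume that $\cB$ and $\tilde\cB$ are finite. The difference $h=\tilde z-z$ satisfies both equations
\[
D_\mp h^\pm=-h^\mp\cdot\nabla\tilde z^\pm-\nabla(\tilde q-q),\qquad
\tilde D_\mp h^\pm=-h^\mp\cdot\nabla z^\pm-\nabla(\tilde q-q).
\]
By \eqref{sym}, $-\nabla(\tilde q-q)=\QQ(h^-\cdot\nabla\tilde z^++h^+\cdot\nabla z^-)$. Expanding $z^\pm$ and $\tilde z^\pm$ dyadically, and using \eqref{M2} and Lemma \ref{bil}, we find
\[
\|h^\mp\cdot\nabla z^\pm\|_{L^2L^2}\le C(R)\,\cB\,[h^\mp]_{Z^\pm},\qquad
\|h^\mp\cdot\nabla\tilde z^\pm\|_{L^2L^2}\le C(R)\,\tilde\cB\,[h^\mp]_{\tilde Z^\pm}.
\]
The quantity $H=\sum_\pm([h^\pm]_{Z^\mp}+[h^\pm]_{\tilde Z^\mp})$ is finite. By \eqref{en},
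\[
H\le4\|h(t_0)\|_2+C(R)|I|^{1/2}(\cB+\tilde\cB)H .
\]
Consequently
\begin{equation}\label{diff}
\|\tilde z-z\|_{L^\infty L^2}\le8\|\tilde z(t_0)-z(t_0)\|_2\qquad\text{if }\ C(R)|I|^{1/2}(\cB+\tilde\cB)\le\tfrac12 .
\end{equation}
After decreasing $T$, this applies on $[0,T]$ to any two solutions from Step 2.

\textbf{Step 4: existence and continuity.} Let smooth data $z_0^{(i)}\in\cU$ converge in $H^s$ to $z_0\in\cU$. Their high-frequency tails are uniformly small. So there are $0<k_1<k_2<\cdots$ such that
\[
\sum_{k\ge k_j}4^{ks}\|P_kz_0^{(i)}\|_2^2\le4^{-j}M^2\qquad\text{for all }i,j.
\]
Let $\omega$ increase by the factor $2^{(1-\sigma)/2}$ at each $k_j$ and be constant in between. Then $\omega$ is admissible, $\omega_k\to\infty$, and $\|z_0^{(i)}\|_{s,\omega}\le C(n,s)M$.

By \eqref{apriori}, the solutions $z^{(i)}$ are bounded in $\|\cdot\|_{s,\omega}$, so their $H^s$ tails are uniformly small. By \eqref{diff}, they form a Cauchy sequence in $C([0,T];L^2)$. Hence they converge in $C([0,T];H^s)$. The limit solves \eqref{Els} with datum $z_0$ and satisfies $|b|\ge\delta/2$.

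Thus the solution map on the dense set of smooth data sends every sequence that converges in $\cU$ to a convergent sequence. By a diagonal argument, it extends to a continuous map $\cU\to C([0,T];\cH^s)$.

\textbf{Step 5: uniqueness.} We first show that $\cB<\infty$ for every $H^s$ solution as in Step 1. Here constants may depend on the solution. By definition,
\begin{equation}\label{ak}
a_k^2\lesssim2^{-2ks}+2^{-ks}F_k .
\end{equation}
Since $\nabla_{t,x}z\in L^\infty H^{s-1}$ and $Z^\pm$ are bounded, we have $F_k\lesssim2^{k(1-s)}$. Hence the bound
\begin{equation}\label{alpha}
a_k\lesssim2^{k(\alpha-s)}
\end{equation}
holds with $\alpha=\frac12$. Suppose that \eqref{alpha} holds for some $\alpha$ with $\nu\le\alpha\le\frac12$. As $2\alpha<s$, \eqref{basic} gives
\[
F_k\lesssim\sum_{j\ge k-4}2^{j(\alpha-s)}2^{j(\alpha-\nu/2)}\lesssim2^{k(2\alpha-\nu/2-s)} .
\]
By \eqref{ak}, the bound \eqref{alpha} then holds with $\alpha-\nu/4$ in place of $\alpha$. After finitely many steps it holds with some $\alpha<\nu$, and so $\cB<\infty$.

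Now let $z$ be the solution from Step 4, and let $\tilde z$ be any $H^s$ solution with the same datum. Let $[0,t_0]$ be the largest interval on which they agree. Suppose that both are defined beyond $t_0$. By \eqref{holder}, both satisfy the assumptions of Step 1 on a short interval $I$ starting at $t_0$. There $\cB$ and $\tilde\cB$ are finite, and they do not increase when $I$ shrinks. So \eqref{diff} gives $\tilde z=z$ slightly beyond $t_0$, a contradiction.

\textbf{Step 6: the flow.} Consider a smooth solution from Step 2 with $\|z_0\|_{s,\omega}\le C(n,s)M$. Put $Y=X-\id\in C^1([0,T];H^\infty)$. By Lemma \ref{flows},
\begin{equation}\label{Y}
\partial_tY=v\circ X,\qquad b_0\cdot\nabla Y=(b-b_\infty)\circ X-(b_0-b_\infty).
\end{equation}
Let $\cN(t)$ be the quantity of Lemma \ref{mult} for $Y(t)$, with $\tau=T\le\tau_0$. It is continuous and vanishes at $t=0$. Suppose that $C\cN\le\frac12$ on $[0,t]$, where $C$ is the constant of that lemma. Then $|\nabla Y|\le\frac12$ on this interval.

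Composition with $X$ and its adjoint, composition with $X^{-1}$, are then bounded on $H^1$. Therefore $\|P_k(f_j\circ X)\|_2\lesssim2^{-|j-k|}\|f_j\|_2$. Consecutive weights $2^{k\sigma}\omega_k$ have ratio between $1$ and $2^{(1+\sigma)/2}<2$. So Schur's test gives
\begin{equation}\label{compo}
\|f\circ X\|_{r,\omega}\lesssim\|f\|_{r,\omega}
\end{equation}
for $r=\sigma$. Since $\nabla(f\circ X)=(\nabla f\circ X)(E+\nabla Y)$, Lemma \ref{mult} extends \eqref{compo} successively to $r=\sigma+1,\dots,s$.

Now \eqref{Y} and \eqref{apriori} give $\|Y\|_{s,\omega}\lesssim T$ and $\|b_0\cdot\nabla Y\|_{s,\omega}\lesssim1$. Thus $\cN\lesssim T^{1/2}$ on $[0,t]$, which improves the assumption if $T$ is small. We conclude that on all of $[0,T]$,
\begin{equation}\label{flowbd}
|\nabla Y|\le\tfrac12,\qquad\|Y\|_{s,\omega}+\|z\circ X\|_{s,\omega}\lesssim1 .
\end{equation}

For any $C^1$ curve $\gamma$, we have $\frac d{dt}X^{-1}(t,\gamma)=\nabla X^{-1}(t,\gamma)\,(\dot\gamma-v(t,\gamma))$. As $|\nabla X|\le\frac32$ and $|\nabla X^{-1}|\le2$, this gives
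\begin{equation}\label{curve}
|\gamma(t)-X(t,\gamma(0))|\le3\int_0^t|\dot\gamma(t')-v(t',\gamma(t'))|\,dt' .
\end{equation}
Return to the sequence of Step 4. Applying \eqref{curve} to the flow $X^{(i)}$ and the curves $X^{(j)}(\cdot,y)$, we get
\[
\|X^{(i)}-X^{(j)}\|_{L^\infty L^2}\le3\|v^{(i)}-v^{(j)}\|_{L^1L^2}\to0 .
\]
The flows preserve volume, and $z$ can be approximated in $C([0,T];L^2)$ by functions that are Lipschitz in $x$. Hence $z^{(i)}\circ X^{(i)}$ is also Cauchy in $C([0,T];L^2)$. By \eqref{flowbd}, both $Y^{(i)}$ and $z^{(i)}\circ X^{(i)}$ converge in $C([0,T];H^s)$, and in particular uniformly.

The limit $X$ preserves volume and satisfies \eqref{Y} and $|\nabla X-E|\le\frac12$. If $\gamma$ is any trajectory of $v$, then \eqref{curve} for $X^{(i)}$ gives $\gamma(t)=X(t,\gamma(0))$ in the limit. Continuous dependence follows as in Step 4. This proves Theorem \ref{thmA}. \qed

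\section{Proof of Theorem \ref{thmB} and Proposition \ref{propC}}\label{sec:B}

After a rotation and a scaling $(v,b)(t,x)\mapsto c\,(v,b)(ct,x)$, we may assume that $b_\infty=e_1$.

\subsection{Wave packets}\label{ss:pack}
Let $V$ be a smooth divergence-free field, bounded together with all its derivatives, and let $X_V$ be its flow. Given a unit vector $\xi$, define the phase $\varphi$ by $\varphi(t,X_V(t,y))=\xi\cdot y$, and put $\zeta=\nabla\varphi$. Then
\[
D_V\varphi=0,\qquad\zeta\circ X_V=(\nabla X_V)^{-\mathrm T}\xi\ne0 .
\]
For a smooth vector amplitude $a$ with $a\cdot\zeta=0$ and for $N\geq1$, define
\[
\cW_N[a]^j=\partial_k\Big(\frac{a^j\zeta^k-\zeta^ja^k}{\ii N|\zeta|^2}\,e^{\ii N\varphi}\Big).
\]
This field is divergence-free by antisymmetry. It equals $(a+N^{-1}a')e^{\ii N\varphi}$, where $a'$ is smooth and independent of $N$. For a scalar $\beta$, we also have
\begin{equation}\label{grad}
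\beta\zeta e^{\ii N\varphi}=\nabla\big(\beta e^{\ii N\varphi}/(\ii N)\big)+\ii N^{-1}e^{\ii N\varphi}\nabla\beta .
\end{equation}

\begin{lemma}\label{packet}
Let $a_0$ be smooth and real, with $a_0\cdot\xi=0$. Let $a$ solve the linear transport equation
\[
D_Va=\beta\zeta,\qquad\beta=|\zeta|^{-2}\,\zeta\cdot(a\cdot\nabla V),\qquad a(0)=a_0 .
\]
Then $a\cdot\zeta=0$ and $|a\circ X_V|=|a_0|$. Moreover,
\[
D_V\cW_N[a]=\nabla\big(\beta e^{\ii N\varphi}/(\ii N)\big)+N^{-1}(D_Va'+\ii\nabla\beta)e^{\ii N\varphi}.
\]
\end{lemma}

\begin{proof}
Differentiating $D_V\varphi=0$ gives $a\cdot D_V\zeta=-\zeta\cdot(a\cdot\nabla V)$, so $D_V(a\cdot\zeta)=0$. Then $D_V|a|^2=2\beta\,a\cdot\zeta=0$. The last formula follows from $D_V\varphi=0$ and \eqref{grad}.
\end{proof}

\subsection{A shear in a thin tube}\label{ss:tube}

\begin{lemma}\label{tube}
Let $0<s\le s_*$ and $T,\eta,R>0$. There is a smooth solution on $[0,T]$ with $b_0\equiv e_1$ such that
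\[
0<\|z(0)\|_{H^s}\le2\eta,\qquad\|z(T)\|_{H^s}\ge R\|z(0)\|_{H^s}.
\]
\end{lemma}

\begin{proof}
We use three large parameters, chosen in this order: $L\ge4$, then $\kappa$, then $\lambda$. Fix real functions $\phi\in C_c^\infty((-T,0))$ and $\chi\in C_c^\infty((0,T))$ with $\phi\ge0$, $\int\phi=2$ and $\|\chi\|_2=1$. Put $\Phi(r)=\frac12\int_r^\infty\phi$.

\textbf{Step 1: the shear profile.} Let $\psi_0$ be a real radial Schwartz function on $\R^{n-1}$, with Fourier support in $1\le|\xi'|\le\frac32$ and $\partial_2^2\psi_0(0)=1$. Set
\[
\psi(x')=\frac LJ\sum_{j=1}^J4^{-j}\psi_0(2^jx'),\qquad g=\partial_2\psi .
\]
Then $\nabla g(0)=Le_2$. The summands have disjoint Fourier supports and $s_*=\frac{n-1}2+1$, so $\|g\|_{H^{s_*}(\R^{n-1})}\lesssim LJ^{-1/2}$. Fix $J$ so large that
\begin{equation}\label{gsmall}
\|\phi\|_2\|g\|_{H^{s_*}}\le\eta/L .
\end{equation}

\textbf{Step 2: the packet profile.} Choose a real $\alpha\in C_c^\infty(\R^{n-1})$ with $\|\alpha\|_2=1$, supported where $|\nabla g-Le_2|\le1$. Apply Lemma \ref{packet} with time variable $\tau\in[0,1]$ and with
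\[
V=g(x')e_1,\qquad\xi=e_1,\qquad a_0=\alpha(x')e_2 .
\]
Then $\varphi=x_1-\tau g(x')$, and all amplitudes are independent of $x_1$. Thus $\cW_\kappa[a]=e^{\ii\kappa x_1}\tilde f(\tau,x')$, where $\tilde f=(a+\kappa^{-1}a')e^{-\ii\kappa\tau g}$ and $|a|=|\alpha|$.

Let $\PP_\kappa$ be the Fourier multiplier in $x'$ with symbol $\Pi(\kappa,\xi')$. It is an orthogonal projection. We have $\PP_\kappa\tilde f=\tilde f$, and Lemma \ref{packet} gives $\|\partial_\tau\tilde f+\ii\kappa\PP_\kappa(g\tilde f)\|_2=O(\kappa^{-1})$. Let $f$ be the exact solution of
\begin{equation}\label{prof}
\partial_\tau f+\ii\kappa\PP_\kappa(gf)=0,\qquad f(0)=\eta\kappa^{-s}\tilde f(0).
\end{equation}
The generator is bounded on every Sobolev space, so $f\in C^\infty([0,1];H^\infty(\R^{n-1}))$. It preserves the range of $\PP_\kappa$ and is skew-adjoint there. Hence $\PP_\kappa f=f$, and by Duhamel's formula
\begin{equation}\label{f1}
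f(1)=\eta\kappa^{-s}\big(a(1)e^{-\ii\kappa g}+O_{L^2}(\kappa^{-1})\big).
\end{equation}

Take $\Theta\in C_c^\infty(\{|\xi'|>L/2\})$ with $0\le\Theta\le1$ and $\Theta=1$ on $\{|\xi'+Le_2|\le1\}$. Write the multiplier $\Theta(D/\kappa)$ as a convolution and rescale. Dominated convergence then shows that, in $L^2$,
\[
e^{\ii\kappa g}\,\Theta(D/\kappa)\big(a(1)e^{-\ii\kappa g}\big)\longrightarrow\Theta(-\nabla g)a(1)=a(1)\qquad(\kappa\to\infty).
\]
Together with \eqref{f1} and the formula for $f(0)$, this gives
\begin{equation}\label{fnorm}
\liminf_{\kappa\to\infty}\|f(1)\|_{\dot H^s}\ge\eta(L/2)^s,\qquad\lim_{\kappa\to\infty}\|(\kappa^2-\Delta)^{s/2}f(0)\|_2=\eta .
\end{equation}

\textbf{Step 3: an approximate solution.} Now fix $\kappa$. Implicit constants may depend on everything except $\lambda$. Define
\begin{align*}
S^\pm&=\lambda^{-1}\phi(x_1\pm t)\,g(\lambda x')\,e_1,\\
U^+&=\lambda^{-1}\RE\big[e^{\ii\kappa\lambda(x_1+t)}\chi(x_1+t)\,f(\Phi(x_1-t),\lambda x')\big],\\
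U^-&=\lambda^{-1}\RE\big[e^{\ii\kappa\lambda(x_1-t)}\chi(x_1-t)\,f(0,\lambda x')\big].
\end{align*}
On the support of $\chi(x_1+t)$, the function $\Phi(x_1-t)$ equals $0$ at $t=0$ and $1$ at $t=T$. In particular $S^++U^+=S^-+U^-$ at $t=0$. We take the datum
\[
z_0^+=z_0^-=v_0=\PP(S^++U^+)|_{t=0},
\]
for which $b_0\equiv e_1$.

Call a family $h$ \emph{negligible}, and write $h\simeq0$, if $\sup_t\|\nabla^jh\|_2=O(\lambda^{j-s_*-1})$ for all $j\ge0$. In that case $\|\nabla^jh\|_\infty=O(\lambda^{j-3/2})$ and $\PP h\simeq0$. Also $h\cdot\nabla u\simeq0$ and $u\cdot\nabla h\simeq0$ whenever $\|\nabla^ju\|_\infty=O(\lambda^{j-1})$ for all $j\ge0$.

For a profile $B\in C^\infty([0,T];H^\infty(\R^n))$, put $B^\lambda(t,x)=B(t,x_1,\lambda x')$. Then $\lambda^{-2}e^{\ii\kappa\lambda\vartheta}B^\lambda\simeq0$ for every real linear function $\vartheta(t,x_1)$. Since $|\Pi(\kappa+\xi_1/\lambda,\xi')-\Pi(\kappa,\xi')|\lesssim|\xi_1|/\lambda$, we also have
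\begin{equation}\label{PP}
\PP\big(\lambda^{-1}e^{\ii\kappa\lambda(x_1\pm t)}B^\lambda\big)\simeq\lambda^{-1}e^{\ii\kappa\lambda(x_1\pm t)}(\PP_\kappa B)^\lambda .
\end{equation}
Thus $\PP U^\pm\simeq U^\pm$. Likewise $\PP S^\pm\simeq S^\pm$, because $S^\pm-\lambda^{-2}\phi'(x_1\pm t)\psi(\lambda x')e_2$ is divergence-free.

Set $u^\pm=\PP(S^\pm+U^\pm+c^\pm)$, with negligible correctors $c^\pm$ to be chosen. Since $(\partial_t\mp\partial_1)S^\pm=0$,
\[
\cR^\pm[u]\simeq\PP\big[(\partial_t\mp\partial_1)(U^\pm+c^\pm)+(S^\mp+U^\mp)\cdot\nabla(S^\pm+U^\pm)\big].
\]
We go through the terms on the right.
\begin{itemize}
\item We have $(\partial_t+\partial_1)U^-=0$. The fields $S^+$ and $U^-$ have disjoint supports, so they do not interact. Also $S^\mp\cdot\nabla S^\pm\simeq0$, because only the derivative $\partial_1$ occurs.
\item Since $(\partial_t-\partial_1)\Phi(x_1-t)=\phi(x_1-t)$, we have
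\[
(\partial_t-\partial_1)U^++S^-\cdot\nabla U^+\simeq\lambda^{-1}\RE\big[e^{\ii\kappa\lambda(x_1+t)}\chi(x_1+t)\phi(x_1-t)(\partial_\tau f+\ii\kappa gf)\big],
\]
where the last factor is evaluated at $(\Phi(x_1-t),\lambda x')$. Its image under $\PP$ is negligible, by \eqref{PP} and \eqref{prof}.
\item There remain $U^-\cdot\nabla U^+$ in $\cR^+$, and $U^+\cdot\nabla(S^-+U^-)$ in $\cR^-$. Up to negligible errors, these are finite sums of terms $\lambda^{-1}\RE[e^{\ii\kappa\lambda\vartheta}B^\lambda]$. The phases are $\vartheta\in\{2x_1,2t\}$ in $\cR^+$, and $\vartheta\in\{2x_1,2t,x_1+t\}$ in $\cR^-$. In each case $d=(\partial_t\mp\partial_1)\vartheta\neq0$. We cancel such a term, up to a negligible error, by including $-\lambda^{-2}\RE[e^{\ii\kappa\lambda\vartheta}B^\lambda/(\ii\kappa d)]$ in $c^\pm$.
\end{itemize}
With this choice, $\cR[u]\simeq0$ and $z_0-u(0)\simeq0$.

\textbf{Step 4: the exact solution.} We have $\|\nabla^ju\|_\infty=O(\lambda^{j-1})$ and $\lambda^{1+n/2}\lambda^{-s_*-1}=\lambda^{-1/2}\to0$. So Proposition \ref{stab} applies for large $\lambda$. The solution is smooth on $[0,T]$, and \eqref{semi} gives
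\begin{equation}\label{close}
\|z^\pm-S^\pm-U^\pm\|_{H^s}=O(\lambda^{s-s_*-1}),\qquad\|z^\pm-S^\pm-U^\pm\|_\infty=O(\lambda^{-3/2}).
\end{equation}
By Plancherel's theorem, as $\lambda\to\infty$,
\begin{align*}
\lambda^{s_*-s}\|S^\pm\|_{H^s}&\to\|\phi\|_2\|g\|_{\dot H^s},\\
\lambda^{s_*-s}\|U^+(0)\|_{H^s}&\to2^{-1/2}\|(\kappa^2-\Delta)^{s/2}f(0)\|_2,\\
\lambda^{s_*-s}\|U^+(T)\|_{H^s}&\to2^{-1/2}\|(\kappa^2-\Delta)^{s/2}f(1)\|_2 .
\end{align*}
By \eqref{gsmall} and \eqref{fnorm}, for large $\kappa$ and then large $\lambda$,
\[
\|z(0)\|_{H^s}\le2\eta\lambda^{s-s_*}\le2\eta,\qquad\|z(T)\|_{H^s}\ge\eta\lambda^{s-s_*}\big(\tfrac12(L/2)^s-1\big).
\]
The lemma follows if $L$ was chosen with $\frac12(L/2)^s-1\ge2R$.
\end{proof}

\subsection{Norm inflation in case (a)}
Let $z$ and $z'$ be smooth solutions on $[0,T]$, and put $u=z+z'(\cdot-p)$ for $p\in\R^n$. The residual of $u$ consists of cross terms. It tends to $0$ in $C([0,T];H^m)$ as $|p|\to\infty$. By Proposition \ref{stab} with $\lambda=1$, the solution with datum $u(0)$ is smooth on $[0,T]$ for large $|p|$, and it equals $u+o(1)$ in $C([0,T];H^m)$. Moreover,
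\[
\|u(t)\|_{H^s}^2\to\|z(t)\|_{H^s}^2+\|z'(t)\|_{H^s}^2 .
\]

Smooth data are dense in $\cD$, so we may assume that $z_0$ is smooth. Choose $T\le\varepsilon$ smaller than its lifespan. Let $z'$ be given by Lemma \ref{tube} with $\eta=\varepsilon/8$ and $R=8\varepsilon^{-2}$. Pick an integer $K$ with $\varepsilon/4\le\sqrt K\|z'(0)\|_{H^s}\le\varepsilon/2$. Add to $z_0$, one after another, $K$ sufficiently distant translates of $z'(0)$. This does not change $b_0$. The resulting solution satisfies $\|\tilde z(0)-z_0\|_{H^s}\le\varepsilon$ and $\|\tilde z(T)\|_{H^s}\ge R\varepsilon/8=\varepsilon^{-1}$.

\subsection{Norm inflation in case (b)}
We may assume that $b_0(0)=0$. We may also assume that $z_0$ is smooth. Indeed, after mollifying we can restore the zero by subtracting from $b_0$ a small linear combination of $n$ fixed divergence-free fields in $C_c^\infty$ whose values at $0$ are $e_1,\dots,e_n$. Fix a large number $L$, and put $\eta=\varepsilon/4$.

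\textbf{Step 1: a hyperbolic zero.} Let $\psi_0$ be a real radial Schwartz function on $\R^n$, with Fourier support in $1\le|\xi|\le\frac32$ and $\partial_1^2\partial_2^2\psi_0(0)=1$. For a large integer $\kappa$, set
\[
w=(\partial_1\partial_2^2\psi_0,\,-\partial_1^2\partial_2\psi_0,\,0,\dots,0),\qquad w_\kappa(x)=\kappa^{-2}\sum_{j=1}^{\kappa^3}2^{-j}w(2^jx).
\]
Then $w_\kappa$ is divergence-free and, with $\Sigma=\operatorname{diag}(1,-1,0,\dots,0)$,
\[
w_\kappa(0)=0,\qquad\nabla w_\kappa(0)=\kappa\Sigma,\qquad\|w_\kappa\|_{H^{n/2+1}}\lesssim\kappa^{-1/2}.
\]
Let $z$ be the smooth solution with datum $(z_0^++w_\kappa,z_0^-)$. Its initial magnetic field $b_\kappa=b_0+\frac12w_\kappa$ vanishes at $0$. For large $\kappa$ we have $\|z(0)-z_0\|_{H^s}\le\eta$.

We claim that $z$ exists up to the time $t_0=L/\kappa$ when $\kappa$ is large. Put $B^\pm=\sum_k2^{k(n/2+1)}\|P_kz^\pm\|_2$. The $L^2$ energy estimate for $P_kz^\pm$, Lemma \ref{comm} and \eqref{M1} give
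\[
B^\pm(t)\le B^\pm(0)+C\int_0^tB^+B^-\,dt' .
\]
Here $B^+(0)\le C_1\kappa$ and $B^-(0)\le C_1$, with $C_1$ independent of $\kappa$. As long as $t\le t_0$ and $B^+\le2C_1\kappa$, Gronwall's inequality gives $B^-\le C_1e^{2CC_1L}$. A second application gives $B^+\le C_1\kappa\,e^{C(L)/\kappa}\le\frac32C_1\kappa$ for large $\kappa$. By continuity, these bounds hold up to $\min(t_0,T^*)$. Since $\|\nabla z\|_\infty\lesssim B^++B^-$, the claim follows.

\textbf{Step 2: a large deformation.} The flow $\Psi$ of $b_\kappa$ fixes the origin. By Lemma \ref{flows},
\[
(\nabla X_-(t_0,0))^{-1}\,\nabla X_+(t_0,0)=\nabla\Psi_{2t_0}(0)=\exp\big(L\Sigma+2L\kappa^{-1}\nabla b_0(0)\big).
\]
Fix $\kappa$ so large that Step 1 applies, $t_0\le\varepsilon$, and this matrix has norm at least $e^L/2$. A matrix $G$ of determinant one satisfies $|G|\le|G^{-1}|^{n-1}$. So for at least one sign,
\[
|(\nabla X_\pm(t_0,0))^{-1}|>\Lambda:=\tfrac12e^{L/n}.
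\]
The rest of the argument is symmetric in the two signs, and we assume that this holds for $X_-$.

Since $\nabla b_\kappa(0)\ne0$, there are points arbitrarily close to $0$ where $b_\kappa\ne0$. By continuity, we can therefore find a unit vector $\xi$ and a closed ball $\Omega$ such that
\[
|(\nabla X_-(t_0,y))^{-\mathrm T}\xi|>\Lambda\quad\text{and}\quad b_\kappa(y)\cdot\xi\ne0\qquad\text{for all }y\in\Omega .
\]
In particular $0\notin\Omega$.

\textbf{Step 3: the packet.} Use Subsection \ref{ss:pack} with $V=Z^-$, with this $\xi$, and with an amplitude $a_0\perp\xi$ supported in $\Omega$ such that $\|a_0\|_2=1$. By Lemma \ref{flows},
\[
(D_+\varphi)\circ X_-=2(b\cdot\zeta)\circ X_-=2b_\kappa\cdot\xi .
\]
So $D_+\varphi\ne0$ on the support of $a$. Define $u=z+h$, where
\[
h^+=\eta N^{-s}\RE\cW_N[a],\qquad h^-=\eta N^{-s-1}\RE\cW_N[c],\qquad c=\frac{\ii\,\Pi(\zeta)(a\cdot\nabla z^-)}{D_+\varphi}.
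\]
Then $\|\nabla^ju\|_\infty=O(N^{j-1})$ for $j\ge1$, and
\[
\cR^\pm[u]=\PP\big(D_\mp h^\pm+h^\mp\cdot\nabla z^\pm+h^\mp\cdot\nabla h^\pm\big).
\]
We estimate the residual in the norm $\|\cdot\|_{(N)}$. All amplitudes have compact support. The quadratic terms are $O(N^{-2s})$, and $2s\geq s+1$. The term $h^-\cdot\nabla z^+$ is $O(N^{-s-1})$, and so is $\PP D_-h^+$, by Lemma \ref{packet}. Finally,
\[
D_+h^-+h^+\cdot\nabla z^-=\eta N^{-s}\RE\big[(\ii cD_+\varphi+a\cdot\nabla z^-)e^{\ii N\varphi}\big]+O(N^{-s-1}).
\]
By the choice of $c$, the amplitude in brackets is parallel to $\zeta$, so \eqref{grad} applies. Altogether $\|\cR[u]\|_{(N)}=O(N^{-s-1})$.

Since $s>\frac n2$, Proposition \ref{stab} applies with $\lambda=N$ large. The solution $\tilde z$ with datum $u(0)$ is smooth on $[0,t_0]$, and $\|\tilde z-u\|_{H^s}=O(N^{-1})$. Its datum belongs to $\cD$, because $h(0)$ is supported in $\Omega$. Also $\|h(0)\|_{H^s}\le2\eta$ for large $N$.

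Let $p=\RE\cW_N[a](t_0)$. As $N\to\infty$,
\[
\|p\|_2\to2^{-1/2},\qquad N^{-1}\|\nabla p\|_2\to2^{-1/2}\big\||\zeta(t_0)|\,a(t_0)\big\|_2\ge2^{-1/2}\Lambda .
\]
Since $s\ge1$, interpolation gives $\|p\|_{H^s}\ge\|\nabla p\|_2^s\|p\|_2^{1-s}$. Hence $\|\tilde z(t_0)-z(t_0)\|_{H^s}\ge\eta\Lambda^s/2$ for large $N$. One of the two solutions $z,\tilde z$ thus has norm at least $\eta\Lambda^s/4$ at time $t_0$. Both data lie in $\cD$, within distance $\varepsilon$ of $z_0$. It suffices to have chosen $L$ with $\eta\Lambda^s/4\ge\varepsilon^{-1}$. This proves part (1) of Theorem \ref{thmB}.

\subsection{Generic nonexistence}
We first recall the standard weak-strong uniqueness argument; see \cite{Wie} for the Euler case. Let $z$ be an $H^s$ solution and $\tilde z$ a smooth solution with the same datum. Put $h=z-\tilde z$. Testing \eqref{Els} with $\tilde z^\pm$ gives
\[
\frac d{dt}\int z^\pm\cdot\tilde z^\pm\,dx=\int z^\pm\cdot(h^\mp\cdot\nabla\tilde z^\pm)\,dx=\int h^\pm\cdot(h^\mp\cdot\nabla\tilde z^\pm)\,dx .
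\]
With the energy inequality, this yields $\|h(t)\|_2^2\lesssim\int_0^t\|\nabla\tilde z\|_\infty\|h\|_2^2\,dt'$. Hence $z=\tilde z$ wherever both are defined.

For $j\ge1$, let $\cD_j$ be the set of data in $\cD$ that have an $H^s$ solution on $[0,1/j]$ with $\sup_t\|z(t)\|_{H^s}\le j$. Every datum in $\cD$ with a local $H^s$ solution lies in some $\cD_j$.

The set $\cD_j$ is closed. Indeed, take a convergent sequence of data in $\cD_j$. The corresponding solutions are bounded in $L^\infty H^s$, and their time derivatives are bounded in $L^\infty H^{-m}$. Since $s>0$, the theorems of Rellich and Arzel\`a--Ascoli give a subsequence that converges in $C([0,1/j];L^2_{\rm loc})$. The products $z^\pm\otimes z^\mp$ are bounded in $L^1$ and converge locally in $L^1$, so the limit solves \eqref{Els}. The $H^s$ bound and the energy inequality pass to the limit by weak lower semicontinuity.

By part (1) with $\varepsilon<1/j$ and by weak-strong uniqueness, $\cD_j$ has empty interior in $\cD$. Since $\cD$ is a complete metric space, Baire's theorem shows that $\cD\setminus\bigcup_j\cD_j$ is a dense $G_\delta$ set. This completes the proof of Theorem \ref{thmB}. \qed

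\subsection{Proof of Proposition \ref{propC}}
Let $z$ be the solution constructed in Subsection \ref{ss:tube}, with $\eta=\varepsilon/2$. Let $\bar z$ be constructed in the same way with $g=\psi=0$, keeping $\alpha,\kappa$ and $\lambda$. The initial profile $f(0)$ is unchanged, and the profile of $\bar z$ equals $f(0)$ for all $\tau$. Both data have norm at most $\varepsilon$. By \eqref{gsmall}, for large $\lambda$,
\begin{equation}\label{datadiff}
\|v_0-\bar v_0\|_{H^s}=\|\PP S^+(0)\|_{H^s}\le2\eta L^{-1}\lambda^{s-s_*}.
\end{equation}
By Lemma \ref{flows}, $(\partial_t+\partial_1)X=Z^+\circ X$ and $X(t,y)=X_-(t,y+te_1)$. The norm to be estimated is therefore $\|\nabla d\|_{H^{s-1}}$, where $d=(z^+\circ X_--\bar z^+\circ\bar X_-)(T)$.

Write $X_-(t,y)=y-te_1+\lambda^{-1}\Xi(t,y)$. By \eqref{close},
\[
\partial_t\Xi=\lambda(S^-+U^-)(t,X_-)+O(\lambda^{-1/2})=O(1).
\]
The term $\lambda U^-(t,X_-)$ is the real part of $e^{-2\ii\kappa\lambda t}$ times a function that is bounded together with its time derivative. Its time integral is thus $O(\lambda^{-1})$. As $S^-$ is parallel to $e_1$, the last $n-1$ components of $\Xi$ are $o(1)$ as $\lambda\to\infty$. For $0\le y_1\le T$ we have $\int_0^T\phi(y_1-2t)\,dt=1$, and hence $\Xi(T,y)=g(\lambda y')e_1+o(1)$. Inserting this into \eqref{close}, we find that uniformly for $0\le y_1\le T$,
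\[
\lambda d(y)=\RE\big[e^{\ii\kappa\lambda y_1}\chi(y_1)\,(e^{\ii\kappa g}f(1)-f(0))(\lambda y')\big]+o(1).
\]

By \eqref{f1}, $e^{\ii\kappa g}f(1)-f(0)=\eta\kappa^{-s}(\theta+O_{L^2}(\kappa^{-1}))$, where $\theta=a(1)-a_0\in C_c^\infty(\R^{n-1})$. The vector $a(1)$ is orthogonal to $\zeta=(1,-\nabla g)$. Therefore
\[
|\theta|\ge\frac{|a_0\cdot\zeta|}{|\zeta|}\ge\frac{L-1}{L+2}|\alpha|,\qquad\text{and so}\qquad\|\theta\|_2\ge\tfrac12 .
\]
Put $\Gamma=\sin(\kappa\lambda y_1)\chi(y_1)\theta(\lambda y')$. For large $\kappa$ and then large $\lambda$,
\[
\int d\cdot\partial_1\Gamma\,dy\ge\tfrac14\eta\kappa^{1-s}\lambda^{1-n}\|\theta\|_2^2,\qquad\|\Gamma\|_{H^{1-s}}\le(\kappa\lambda)^{1-s}\lambda^{-\frac{n-1}2}\|\theta\|_2 .
\]
By duality, $\|\nabla d\|_{H^{s-1}}\ge\frac18\eta\lambda^{s-s_*}$. In view of \eqref{datadiff}, it suffices to take $L>16/\varepsilon$. \qed

\section{Appendix: The proof of Proposition \ref{stab}}

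As long as $z$ is smooth, the difference $h=z-u$ satisfies
\[
\partial_th^\pm+\PP\big((u^\mp+h^\mp\mp b_\infty)\cdot\nabla h^\pm+h^\mp\cdot\nabla u^\pm\big)=-\cR^\pm[u].
\]
For $0\le j\le m$, apply $\lambda^{-j}\nabla^j$ and pair the result with $\lambda^{-j}\nabla^jh^\pm$. The projector can be dropped, and the term in which all derivatives fall on $\nabla h^\pm$ integrates to zero. The other terms containing $u$ are controlled by
\[
\lambda^{-j}\|\nabla^ku\|_\infty\|\nabla^{j+1-k}h\|_2\le A\|h\|_{(\lambda)},\qquad1\le k\le j+1 .
\]
For the quadratic term, the Gagliardo--Nirenberg inequalities give the usual bound $\|[\nabla^j,h^\mp\cdot\nabla]h^\pm\|_2\lesssim\|\nabla h\|_\infty\|\nabla^jh\|_2$. Hence
\[
\|h(t)\|_{(\lambda)}\le(1+T)\mu+C\int_0^t(A+\|\nabla h\|_\infty)\|h\|_{(\lambda)}\,dt' .
\]
As long as $\|\nabla h\|_\infty\le1$, Gronwall's inequality gives $\|h\|_{(\lambda)}\le C(T,A)\mu$. By \eqref{semi}, this implies $\|\nabla h\|_\infty\le C'(T,A)\,c\le\frac12$ if $c$ is small. By continuity, both bounds hold on $[0,T]\cap[0,T^*)$. In particular $\nabla z$ stays bounded there, and so $T^*>T$. \qed

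\end{document}
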